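\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cf}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Fluctuations and localization of directed polymers]{Unbounded
fluctuations and the favorite region for directed polymers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the parabolic Anderson model in discrete time on $\ZZ^d$ with
Gaussian noise, whose total mass $Z_t$ is the partition function of the
directed polymer. In every dimension, and throughout the strong disorder phase,
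we first prove that the variance of $\log Z_t$ tends to infinity, at least as
fast as a power of $\log\log t$. To our knowledge its divergence was open for
all $d\ge2$. We then prove that, at most times, nearly all the mass of the
endpoint lies in a single ball of bounded radius. This is the favorite region
conjecture, in the full density form of Bates and Chatterjee. Both results are
derived from the Lyapunov exponents of small order of polymer bridges.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the discrete parabolic Anderson model
\begin{equation}\label{eq:PAM}
u(t,x)=e^{\beta\omega(t,x)}\,\frac1{2d}\sum_{|y-x|=1}u(t-1,y),
\qquad u(0,\cdot)=\delta_0 .
\end{equation}
Here $t\ge1$ is an integer, $x\in\ZZ^d$ with $d\ge1$, $|\cdot|$ is the $\ell^1$
norm, $\beta>0$, and the $\omega(t,x)$ are independent standard Gaussian
variables. Let $S$ be the simple random walk, with law $\mathbf P$. The total
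mass of the solution and the polymer measure are
\[
Z_t=\sum_xu(t,x)=\mathbf E\,e^{\beta\sum_{i=1}^t\omega(i,S_i)},
\qquad
\mu_t(dS)=\frac1{Z_t}\,e^{\beta\sum_{i=1}^t\omega(i,S_i)}\,\mathbf P(dS).
\]
The free energy $\lambda=\lim_t t^{-1}\EE\log Z_t$ is at most $\beta^2/2$. We
work under the hypothesis
\begin{equation}\tag{H}\label{H}
\lambda<\beta^2/2 .
\end{equation}
It holds for all $\beta>0$ when $d=1$ \cite{CV} and when $d=2$ \cite{La} (see
\cite{BN} for the size of the gap). When $d\ge3$ it holds exactly for $\beta$
above a finite critical value \cite{CY}. Junk and Lacoin \cite{JL} proved that
if \eqref{H} fails, then $e^{-\beta^2t/2}Z_t$ has a strictly positive limit. So
\eqref{H} describes the whole strong disorder phase. The book \cite{Co} is a
general reference.

\medskip
Our first question is whether the fluctuations of $\log Z_t$ are unbounded in
this phase. They are predicted to grow like a power of $t$ in low dimensions,
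while physicists disagree about high dimensions. For $d=1$, and for the related
planar growth models, divergence is known; see \cite{PP,NP,Pi,Ch,BC2}. The
general methods of those papers add up the influences of the weights, or
perturb all the weights in a region. They give a divergent bound only because
the series $\sum_t t^{-d}$ diverges for $d=1$. For $d\ge2$ the best
unconditional lower bound that we know on the variance is a constant. The same
obstacle is well known in first-passage percolation \cite{ADH}, where
divergence in all dimensions was obtained for the non-random part of the
fluctuations \cite{Na}.

\begin{theorem}\label{thm:var}
Let $d\ge1$ and assume \eqref{H}. There is $\kappa>0$, depending only on $d$,
such that for all sufficiently large $t$,
\begin{equation}\label{eq:var}
\Var(\log Z_t)\ge(\log\log t)^{\kappa}.
\end{equation}
Moreover, for every $L>0$,
\begin{equation}\label{eq:levy}
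\lim_{n\to\infty}\frac1n\sum_{t=1}^n\
\sup_{x\in\RR}\PP\big(|\log Z_t-x|\le L\big)=0 .
\end{equation}
\end{theorem}

Our second question concerns localization. Under \eqref{H}, the law of the
endpoint has an atom of macroscopic size for a positive fraction of the times
\cite{CH,CSY}. The favorite region conjecture says that nearly all of its mass
lies in one region of bounded diameter. Bates and Chatterjee \cite{BC1} proved
this for a positive fraction of the times. They left open whether the fraction
can be taken close to one, a property they call geometric localization with
full density. The difficulty is to rule out several clusters of comparable mass
far from each other. This has been done for exactly solvable models with $d=1$
\cite{CN,DZ}. See also \cite{BS} for continuous space, and \cite{Ba} for
localization of the path around finitely many trajectories.

\begin{theorem}\label{thm:region}
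Let $d\ge1$ and assume \eqref{H}. For every $\delta>0$ there is $R<\infty$ such
that, almost surely,
\begin{equation}\label{eq:region}
\liminf_{n\to\infty}\frac1n\,
\#\Big\{t\le n:\ \max_{x}\mu_t\big(|S_t-x|\le R\big)\ge1-\delta\Big\}
\ge1-\delta .
\end{equation}
Moreover, for two independent samples $S,S'$ of $\mu_t$,
\begin{equation}\label{eq:corridor}
\lim_{R\to\infty}\limsup_{n\to\infty}\frac1n\sum_{t=1}^n\ \max_{1\le s\le t}
\EE\,\mu_t^{\otimes2}\big(|S_s-S'_s|>R\big)=0 .
\end{equation}
\end{theorem}

Let us record some consequences and limits of these statements.
\begin{enumerate}
\item By \eqref{eq:levy} and \cite{JL}, the sequence $\log Z_t$ can be centered
so as to be tight if and only if \eqref{H} fails.
\item Hypothesis \eqref{H} is also necessary for \eqref{eq:region}, because
otherwise $\max_x\mu_t(S_t=x)$ tends to zero \cite{CH,CSY,JL}.
\item On a tree at low temperature the centered free energy is tight \cite{Ma},
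and the mass is shared among distant clusters \cite{BRV}. In both respects no
finite dimension behaves like the tree.
\item The rate in \eqref{eq:var} is far below the predicted one, and for $d=1$
better rates are known. We do not prove that the fluctuation exponent is
positive.
\end{enumerate}

Our approach has a parallel in the work of Huang, L\^e and Nualart \cite{HLN} on the
continuous equation. They compute the moment Lyapunov exponents through
bridges, and show that a phase transition at one integer order forces one at
all of them. For this they note that Mehler's formula turns the solution into
the solution with a weaker noise, so that hypercontractivity applies to the
solution as a whole. We work at orders $p<1$. Their argument, with
the reverse hypercontractive inequality, shows that a typical bridge of length
$\tau$ falls short of the free energy by $O(\tau^{3/4})$. We also transfer the
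strict inequality \eqref{H} from order one to every smaller order. In this step
hypercontractivity is not enough, since it changes $\beta$, and we use the
polynomial growth of $\ZZ^d$. The step was suggested by the way rare favorable
stretches are collected in \cite{Ju,JL}.

The outcome is that bridges exceed the free energy by $h$ with probability at
least $e^{-ph}$, for $p$ as small as we like. Inserting such bridges into the
polymer shows that its marginals have bounded fractional moments of every
order. This makes it cheap to raise one weight on a sampled path by a large
amount. As in \cite{Ch,BC2}, a cheap perturbation gives anti-concentration.
Because only one weight is changed, its cost is affordable in any dimension.

\medskip
Section \ref{sec:prelim} sets up bridges and hypercontractivity. Section
\ref{sec:lyap} treats the exponents of small order, and Section \ref{sec:frac}
the fractional moments of the marginals. The anti-concentration inequality is
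in Section \ref{sec:anti}. Theorems \ref{thm:var} and \ref{thm:region} are
proved in Sections \ref{sec:var} and \ref{sec:region}. Two technical lemmas are
deferred to Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

From now on \eqref{H} is in force. Constants $c,C,C_1,\dots$ depend only on $d$
and $\beta$, and $c,C$ may change from line to line. We put $\xi=\beta\omega$
and $V_t=(2t+1)^d$, and we write $\cf_t$ for the $\sigma$-field of the weights
up to time $t$.

\subsection{Bridges and Lyapunov exponents}
For $s\le t$, the bridges from $(s,x)$ to $(t,y)$ have total weight
\[
Z_{s,t}(x,y)=\mathbf E\Big[e^{\sum_{i=s+1}^t\xi(i,S_i)}\one_{\{S_t=y\}}
\,\Big|\,S_s=x\Big].
\]
These kernels compose as matrices and are independent over disjoint time
intervals. Their law is invariant under translations and under $x\mapsto-x$. We
set
\[
Z_{s,t}(x,\cdot)=\sum_yZ_{s,t}(x,y),\qquad
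Y_{s,t}=e^{-\lambda(t-s)}Z_{s,t},\qquad Y_t(y)=Y_{0,t}(0,y).
\]
If the walk starts from a finitely supported probability $\nu$, we write
$Z^\nu_t$ and $\mu^\nu_t$ for the partition function and the polymer measure,
and $a^\nu_t=\EE\log Z_t^\nu$. The superscript is dropped when $\nu=\delta_0$.
Jensen's inequality gives $a_t^\nu\ge a_t\ge0$ and $a_{t+s}\ge a_t+a_s$. Hence
$0\le a_t\le\lambda t$. We also put $\sigma_t^2=\Var(\log Z_t)$.

For $0<p\le1$ define
\[
\Theta_t(p)=\sum_xY_t(x)^p,\qquad G_t(p)=\EE\,\Theta_t(p).
\]
The next lemma is essentially contained in \cite{CV}.

\begin{lemma}\label{lem:psi}
We have $G_{t+s}(p)\le G_t(p)G_s(p)$, and $\psi(p)=\lim_tt^{-1}\log G_t(p)$
exists. The function $\psi$ is nonnegative and nondecreasing, with
$\psi(1)=\beta^2/2-\lambda>0$. For all $t$ and $x$, and all even $\tau$,
\begin{equation}\label{eq:psi}
G_t(p)\ge e^{t\psi(p)}\ge1,\qquad \EE Y_t(x)^p\le e^{t\psi(p)},\qquad
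\EE Y_\tau(0)^p\ge V_\tau^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $(a+b)^p\le a^p+b^p$, for $s\le t$ we have
\begin{equation}\label{eq:cond}
\EE[\Theta_t(p)\mid\cf_s]\le\Theta_s(p)\,G_{t-s}(p).
\end{equation}
Thus $G_t(p)$ is submultiplicative and $\psi(p)=\inf_tt^{-1}\log G_t(p)$. Also
$G_t(p)\ge\EE(e^{-\lambda t}Z_t)^p\ge e^{p(a_t-\lambda t)}$, so $\psi(p)\ge0$.
Concatenating $k$ bridges with displacement $x$ gives
$G_{kt}(p)\ge(\EE Y_t(x)^p)^k$, which yields the second bound in
\eqref{eq:psi}. That bound and Jensen's inequality give
$\psi(p')\le(p'/p)\psi(p)$ for $p'<p$. The value of $\psi(1)$ follows from
$\EE Z_t=e^{\beta^2t/2}$. Finally, some $x$ has
$\EE Y_{\tau/2}(x)^p\ge1/V_\tau$. Going to $x$ and back gives the last bound.
\end{proof}

\subsection{Mehler's formula and hypercontractivity}
Let $(P_r)_{r\ge0}$ be the Ornstein--Uhlenbeck semigroup of the field $\omega$.
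We use the following case of Borell's reverse hypercontractive inequality
\cite{Bo}: if $f>0$, $0<p<1$ and $e^{-2r}=1-p$, then
\begin{equation}\label{eq:borell}
\frac1p\log\EE f^p\le\EE\log P_rf .
\end{equation}
The next proof follows the argument in Section 8 of \cite{HLN}. The inequality
itself can also be obtained from Gaussian concentration.

\begin{lemma}\label{lem:hyper}
Let $Z(\beta)=\sum_\pi c_\pi\exp\{\beta\sum_{i=1}^t\omega(i,\pi_i)\}$ be a
finite sum over paths, with $c_\pi>0$. For $0<p<1$,
\[
\frac1p\log\EE Z(\beta)^p\le\EE\log Z(\beta)+\frac{p\beta^2t}2 .
\]
\end{lemma}

\begin{proof}
By Mehler's formula, $P_r$ maps $e^{-\beta^2t/2}Z(\beta)$ to
$e^{-\beta'^2t/2}Z(\beta')$, where $\beta'=e^{-r}\beta$. Then \eqref{eq:borell}
gives the claim with $\EE\log Z(\beta')$ on the right. The function
$\beta\mapsto\EE\log Z(\beta)$ is convex and even, so
$\EE\log Z(\beta')\le\EE\log Z(\beta)$.
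\end{proof}

We deduce rough rates of convergence. Sharper ones are proved in \cite{AZ}.

\begin{lemma}\label{lem:rate}
There is $C_1$ such that, with $\Delta(\tau)=C_1\tau^{3/4}$:
\begin{enumerate}
\item[(i)] $\EE\log^-Y_\tau(0)\le\Delta(\tau)$ for every even $\tau\ge2$;
\item[(ii)] if $\nu$ is supported in $[-n^2,n^2]^d$ and $1\le t\le2n$, then
$-\Delta(t)\le a_t^\nu-\lambda t\le\Delta(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $p=\frac12\tau^{-1/4}$ and $Y=Y_\tau(0)$. Lemma \ref{lem:hyper} and
\eqref{eq:psi} give $\EE\log Y\ge-\frac2p\log V_\tau-p\beta^2\tau/2$. Since
$\EE\log Y\le0$, the same lemma gives
\[
\EE\log^+Y\le\frac1p\log(1+\EE Y^p)\le\frac{\log2}p+\frac{p\beta^2\tau}2 .
\]
Now use $\log^-=\log^+-\log$.

(ii) We have $1\le G_t(p)\le V_t\,\EE(e^{-\lambda t}Z_t)^p$. Lemma
\ref{lem:hyper} with $p=\frac12t^{-1/4}$ bounds $a_t-\lambda t$ from below, and
$a_t^\nu\ge a_t$. For the upper bound we use
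$Z_t^\nu\le\max_{x\in\operatorname{supp}\nu}Z_{0,t}(x,\cdot)$, which gives
\[
a_t^\nu\le\frac1p\log\big(V_{n^2}\,\EE Z_t^p\big)
\le\lambda t+\frac1p\log V_{n^2}+\frac{p\beta^2t}2 .
\]
Take $p=\frac12n^{-1/4}$.
\end{proof}

\subsection{Sampling a path by a maximum}\label{sub:gumbel}
We recall the classical Gumbel representation. Fix $t$ and $\nu$. A nearest
neighbor path $\pi=(\pi_0,\dots,\pi_t)$ with $\nu(\pi_0)>0$ has weight
$W(\pi)=\nu(\pi_0)(2d)^{-t}\exp\{\sum_{i=1}^t\xi(i,\pi_i)\}$. Let $(e_\pi)$ be
independent standard exponential variables, independent of $\xi$. From now on
$\PP$ and $\EE$ include them. Put
\[
F=\max_\pi\log\frac{W(\pi)}{e_\pi},
\]
and let $\pi^*$ be the maximizer, which is almost surely unique. Given $\xi$,
the ratios $e_\pi/W(\pi)$ are independent exponentials with rates $W(\pi)$.
Therefore, given $\xi$, the path $\pi^*$ has law $\mu^\nu_t$, and $e^{-F}$ is
an independent exponential with rate $Z_t^\nu$. In particular
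\begin{equation}\label{eq:gumbel}
F=\log Z^\nu_t+\mathsf G,
\end{equation}
where $\mathsf G$ is a standard Gumbel variable independent of $\xi$.

Let $\mathcal A$ be a set of paths that is determined by $\pi^*$ and does not
contain it. Put $\Gamma=F-\max_{\pi\in\mathcal A}\log(W(\pi)/e_\pi)$, with
$\Gamma=\infty$ if $\mathcal A$ is empty. By lack of memory, given $\xi$ and
$\pi^*$, the difference $\min_{\mathcal A}e_\pi/W(\pi)-e^{-F}$ is exponential
with rate $Z^\nu_t\mu_t^\nu(\mathcal A)$ and independent of $F$. Hence
\begin{equation}\label{eq:gap}
\PP(\Gamma\le\log2\mid\xi,\pi^*)
=\frac{\mu^\nu_t(\mathcal A)}{1+\mu^\nu_t(\mathcal A)}
\ge\frac12\,\mu^\nu_t(\mathcal A).
\end{equation}

\section{Lyapunov exponents of small order}\label{sec:lyap}

In this section and in the appendix we fix
\[
\ep=\frac1{8(d+2)},\qquad A=\frac{16(d+1)}{\ep}.
\]

\begin{proposition}\label{prop:psi}
There is $\alpha\ge1$, depending only on $d$, such that
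$\psi(p)\ge\exp(-Cp^{-\alpha})$ for all $0<p\le1$.
\end{proposition}

\begin{proof}
We claim that there is $T_1=T_1(d,\beta)$ such that, for $0<p\le1$ and
$T\ge T_1$,
\begin{equation}\label{eq:descent}
\psi(p)\ge T^{-1}\quad\Longrightarrow\quad\psi((1-\ep)p)\ge T^{-(A+1)} .
\end{equation}
Starting from $p=1$ and $T=\max(T_1,1/\psi(1))$, the claim gives
$\psi((1-\ep)^j)\ge T^{-(A+1)^j}$ for all $j$. Since $\psi$ is nondecreasing,
the proposition follows, with $\alpha$ defined by $(1-\ep)^{-\alpha}=A+1$.

To prove \eqref{eq:descent}, set
\[
p_1=(1-\ep)p,\qquad p_2=(1-2\ep)p,\qquad t=\lceil T^A\rceil,\qquad
U=(3t)^{d+2}.
\]
Assume that $\psi(p)\ge1/T$ and, for a contradiction, that $\psi(p_1)<1/t$.
Below, $\Theta$ and $G$ are always taken at the order $p_2$.

\textit{Step 1: rare bridges.} Lemma \ref{lem:passage} provides
$1\le\tau\le3T\log U$ and $z\in\ZZ^d$ with
$\PP(Y_\tau(z)^p\ge U)\ge U^{-1-\ep}$. The law of $Y_\tau(z)$ has no atoms, so
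equality holds after replacing the level $U$ by some $U'\ge U$. Let
\[
E_{s,x}=\{Y_{s,s+\tau}(x,x+z)^p\ge U'\},\qquad
\mathcal N=\sum_{s=0}^{t-\tau}\ \sum_{x\in[-t,t]^d}\one_{E_{s,x}} .
\]
For $T_1$ large we have $\tau\le t/2$. Also
$\EE\mathcal N\le tV_tU^{-1}\le1/t$.

Sort the pairs $(s,x)$ by $s$ modulo $\tau$ and $x$ modulo $2\tau+1$. There are
at most $D=\tau V_\tau$ classes, and the events in one class are independent.
If $\mathcal N>kD$, then $k$ events occur in some class. A union bound gives
\begin{equation}\label{eq:Ntail}
\PP(\mathcal N>kD)\le(\EE\mathcal N)^k\le t^{-k}.
\end{equation}
We take $k=\lceil(2d+2)/\ep\rceil$.

\textit{Step 2: lower bound.} For all $s,x,y$,
\[
Y_t(y)\ge Y_s(x)\,Y_{s,s+\tau}(x,x+z)\,Y_{s+\tau,t}(x+z,y).
\]
The three factors are independent. On $E_{s,x}$, the $p_2$-th power of the
middle one is at least $U^{1-2\ep}$. Summing over $s,x,y$ and using
submultiplicativity, we get
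\begin{equation}\label{eq:low}
\EE[\Theta_t\,\mathcal N]\ge U^{-3\ep}\sum_{s=0}^{t-\tau}G_sG_{t-\tau-s}
\ge\frac t2\,(3t)^{-3/8}\,G_{t-\tau}.
\end{equation}

\textit{Step 3: upper bound.} By \eqref{eq:psi}, $\EE Y_s(y)^{p_1}\le e$ for all
$s\le t$ and all $y$. Hence $G_\tau\le eV_\tau$, and so
$G_t\le eV_\tau G_{t-\tau}$. We have $\mathcal N\le tV_t$ and
$1-p_2/p_1\ge\ep$. H\"older's inequality and \eqref{eq:Ntail} then give, for
$T_1$ large,
\[
\EE\big[\Theta_t\,\mathcal N\,\one_{\{\mathcal N>kD\}}\big]
\le e\,tV_t^2\,t^{-k\ep}\le1 .
\]
Since $G_{t-\tau}\ge1$, it follows that
\begin{equation}\label{eq:up}
\EE[\Theta_t\,\mathcal N]\le kD\,G_t+1\le(ek\tau V_\tau^2+1)\,G_{t-\tau}.
\end{equation}

Together, \eqref{eq:low} and \eqref{eq:up} give $t^{5/8}\le C\tau^{2d+1}$. But
$\tau\le Ct^{1/A}\log t$ and $(2d+1)/A<1/2$, so this is false when $T_1$ is
large. Therefore $\psi(p_1)\ge1/t\ge T^{-(A+1)}$.
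\end{proof}

We shall use this result through bridges that return to their starting point.

\begin{proposition}\label{prop:loops}
There is $C_2$ with the following property. Let $0<q\le\frac12$, $p=q/8$ and
\[
T=T(q)=\exp(C_2q^{-\alpha}).
\]
Then there are $h_0\in[1,T]$ and an even integer $\tau_0\in[2,Th_0]$ such that
\begin{equation}\label{eq:loops}
\PP\big(\log Y_{k\tau_0}(0)\ge kh_0\big)\ge e^{-pkh_0}
\qquad\text{for all integers }k\ge1 .
\end{equation}
In addition,
\begin{equation}\label{eq:Tlarge}
(9Ty)^d\le e^{py}\qquad\text{for all }y\ge T^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:psi}, we can apply Lemma \ref{lem:passage} at the
order $p/2$, with $T'=\exp(Cq^{-\alpha})$ and $U=(T')^A$. It gives
$\tau\le3T'\log U$ and $z$ with $\PP(Y_\tau(z)\ge U^{2/p})\ge U^{-2}$. The same
bound holds for $-z$. Going to $z$ and back yields \eqref{eq:loops} for $k=1$,
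with $\tau_0=2\tau$ and $h_0=\frac4p\log U$. Concatenation gives all $k$. We
have $\tau_0\le T'h_0$, and $T\ge\max(T',h_0,1/p)$ if $C_2$ is large. Finally,
for $y\ge T^2$ we have $py\ge\sqrt y$ and $9Ty\le9y^{3/2}$. This gives
\eqref{eq:Tlarge} if $C_2$ is large.
\end{proof}

\section{Fractional moments of the polymer marginals}\label{sec:frac}

For $0<q\le\frac12$ and $y\ge1$, define
\[
\Lambda^\nu_{t,s}=\sum_x\mu_t^\nu(S_s=x)^q,\qquad
\eta_t^\nu=\eta_t^\nu(q,y)=\max_{1\le s\le t}\PP\big(\Lambda^\nu_{t,s}>e^y\big).
\]
We also set $b=1/(4d)$.

\begin{proposition}\label{prop:frac}
Let $0<q\le\frac12$, $T=T(q)$ and $y\ge T^2$.
\begin{enumerate}
\item[(i)] If $n\ge1$ and $\nu$ is supported in $[-n^2,n^2]^d$, then
$\frac1n\sum_{t=1}^n\eta^\nu_t\le CTy^{-b}$.
\item[(ii)] For $\nu=\delta_0$ and every $t\ge1$, we have
$\eta_t\le C(1+\sigma_t)Ty^{-b}$.
\end{enumerate}
\end{proposition}

\begin{proof}
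Let $\nu$ be as in (i), and fix $1\le s\le t\le n$. Write
\[
m(x)=\mu^\nu_t(S_s=x),\qquad N(r)=\#\{x:m(x)\ge e^{-r}\},\qquad
\delta_t(\tau)=a^\nu_{t+\tau}-a^\nu_t-\lambda\tau .
\]

\textit{Step 1: inserting a slab.} Let $\tau\ge2$ be even. Insert $\tau$ layers
of fresh independent weights just after time $s$. The new environment gives a
partition function with the law of $Z^\nu_{t+\tau}$. Let $Y'(x)$ be
$e^{-\lambda\tau}$ times the weight of the bridges from $x$ to $x$ across the
new layers. Keep only the paths that enter and leave these layers at the same
point. This shows that the new partition function is at least
$Z_t^\nu e^{\lambda\tau+X}$, where
\[
X=\log\sum_xm(x)Y'(x).
\]
Therefore $\EE X\le\delta_t(\tau)$. By Jensen's inequality,
$X^-\le\sum_xm(x)\log^-Y'(x)$. Since $m$ and $Y'$ are independent, Lemma
\ref{lem:rate}(i) gives
\begin{equation}\label{eq:Xplus}
0\le\EE X^+\le\delta_t(\tau)+\Delta(\tau).
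\end{equation}

\textit{Step 2: counting sites.} Take $p,h_0,\tau_0$ from Proposition
\ref{prop:loops}. Put $y_j=2^{j-1}h_0$ and $\tau_j=2^j\tau_0$, so that
$\tau_j\le2Ty_j$. Let $j_0$ be the first index with $y_{j_0}\ge y$. Then
$y_{j_0}<2y$. For $j\ge j_0$, \eqref{eq:Tlarge} gives
$V_{\tau_j}\le(9Ty_j)^d\le e^{py_j}$.

Apply Step 1 with $\tau=\tau_j$, and suppose that $N(y_j)\ge e^{3py_j}$. Among
the sites counted by $N(y_j)$ we can choose at least $e^{2py_j}$ whose mutual
$\ell^\infty$ distances exceed $\tau_j$. The variables $Y'(x)$ at these sites
are independent. By \eqref{eq:loops}, each is at least $e^{2y_j}$ with
probability at least $e^{-2py_j}$. So, given the original environment, one of
them is that large with probability at least $1/2$, and then $X\ge y_j$. By
\eqref{eq:Xplus},
\begin{equation}\label{eq:count}
\PP\big(N(y_j)\ge e^{3py_j}\big)
\le\frac2{y_j}\big(\delta_t(\tau_j)+\Delta(\tau_j)\big).
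\end{equation}
If $\tau_j>n$, this event is empty. Indeed, then $9Ty_j>4n$, so
$e^{3py_j}\ge(4n)^{3d}$, while $m$ is supported on at most $V_{n^2+n}$ sites.

If $N(y_j)<e^{3py_j}$ for all $j\ge j_0$, then, since $q=8p$ and $py\ge1$,
\[
\Lambda^\nu_{t,s}\le N(y_{j_0})+\sum_{j\ge j_0}N(y_{j+1})e^{-qy_j}
\le e^{6py}+\sum_{j\ge j_0}e^{-2py_j}\le e^y .
\]
The right side of \eqref{eq:count} does not depend on $s$. We conclude that
\begin{equation}\label{eq:eta}
\eta^\nu_t\le\sum_{j\ge j_0,\ \tau_j\le n}
\frac2{y_j}\big(\delta_t(\tau_j)+\Delta(\tau_j)\big).
\end{equation}

\textit{Step 3: the increments.} For $\tau\le n$, telescoping and Lemma
\ref{lem:rate}(ii) give
\[
\frac1n\sum_{t=1}^n\delta_t(\tau)
=\frac1n\sum_{t=n+1}^{n+\tau}(a^\nu_t-\lambda t)
-\frac1n\sum_{t=1}^{\tau}(a^\nu_t-\lambda t)
\le\frac{2\tau}n\Delta(n)\le2\Delta(\tau).
\]
Also $\Delta(\tau)\le C_1\tau^{1-b}$ and
$\sum_{j\ge j_0}\tau_j^{1-b}/y_j\le CTy^{-b}$. Averaging \eqref{eq:eta} over $t$
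proves (i). For (ii), take $n=t$ in \eqref{eq:eta} and use Lemma
\ref{lem:delete}, which states that
$\delta_t(\tau)\le C(1+\sigma_t)\tau^{1-b}$ for $\tau\le t$.
\end{proof}

\section{An anti-concentration inequality}\label{sec:anti}

We use the notation of Section \ref{sub:gumbel}. Adding $\ell\ge0$ to one
weight $\xi(s,\pi^*_s)$ does not change the maximizer $\pi^*$. Let
$I\subset\{1,\dots,t\}$, and let $\Phi$ be a measurable function of $\xi$ and
$(e_\pi)$ with values in $(-\infty,\infty]$. We call $\Phi$ \emph{additive on
$I$} if, for all $s\in I$ and $\ell\ge0$, this operation adds $\ell$ to $\Phi$.
For example, $F$ is additive on $\{1,\dots,t\}$.

\begin{proposition}\label{prop:anti}
There is $C_3$ with the following property. Let $0<q\le\frac12$, $y\ge1$ and
\[
h=\frac4q\Big(y+\log\frac1q\Big).
\]
If $\Phi$ is additive on $I$ and $|I|\ge\exp(C_3h^2)$, then for every $L\ge1$,
\[
\sup_{x\in\RR}\PP(x\le\Phi<x+L)\le C\big(qL+\eta^\nu_t(q,y)\big).
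\]
\end{proposition}

\begin{proof}
Write $\eta=\eta^\nu_t(q,y)$, $m_s(x)=\mu^\nu_t(S_s=x)$ and
$g_s=1/\Lambda^\nu_{t,s}$, so that $g_s\le1$. Let $\varphi$ be the density of
$\xi(s,x)$, and define
\[
\theta(r)=\frac{e^{-2qr}}{\varphi(r)}\,\one_{\{|r|\le h\}},\qquad
w_{s,x}=g_s\,\theta(\xi(s,x))\,\one_{\{\pi^*_s=x\}},\qquad
K=\sum_{s\in I}\sum_xw_{s,x}.
\]
We shall raise the weight of a site chosen with probability $w_{s,x}/K$. The
factor $\theta$ replaces the Gaussian density by a slowly varying one. On
$[-h,h]$ we have $c_0\le\theta\le\exp(Ch^2)$, for a constant $c_0>0$. Put
$K_0=\frac12c_0e^{-y}|I|$. If $C_3$ is large, then $K_0\ge\sup\theta$.

\textit{Step 1: the weight seen by the path.} We claim that for all $s$ and all
$r\in\RR$,
\begin{equation}\label{eq:star}
\sum_x\EE\big[g_s\one_{\{\pi_s^*=x\}}\,\big|\,\xi(s,x)=r\big]
\le2e^{q(|r|+\beta)} .
\end{equation}
Let $f_x=g_sm_s(x)^q$. Then $\sum_xf_x=1$, and
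$\EE[g_s\one_{\{\pi_s^*=x\}}\mid\xi]=g_sm_s(x)\le f_x$. Changing $\xi(s,x)$ by
$\ell$ multiplies the unnormalized mass of $x$ at time $s$ by $e^\ell$, and
leaves the other masses at time $s$ unchanged. So it changes $f_x$ by a factor
at most $e^{q|\ell|}$. As $\PP(|\xi(s,x)|\le\beta)\ge1/2$, we obtain
\[
\EE[f_x\mid\xi(s,x)=r]
\le e^{q(|r|+\beta)}\,\EE\big[f_x\,\big|\,|\xi(s,x)|\le\beta\big]
\le2e^{q(|r|+\beta)}\,\EE f_x .
\]
Summing over $x$ proves \eqref{eq:star}.

\textit{Step 2: two error terms.} Note that $e^{-qh}=q^4e^{-4y}$. By
\eqref{eq:star},
\[
\PP\big(g_s\ge e^{-y},\ |\xi(s,\pi_s^*)|>h\big)
\le e^y\int_{|r|>h}2e^{q(|r|+\beta)}\varphi(r)\,dr\le Ce^{y-qh}\le Cq .
\]
Thus each $s\in I$ satisfies both $g_s\ge e^{-y}$ and $|\xi(s,\pi_s^*)|\le h$,
except with probability $\eta+Cq$. If half of the times in $I$ do so, then
$K\ge K_0$. Markov's inequality gives
\begin{equation}\label{eq:err1}
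\PP(K<K_0)\le2\eta+Cq .
\end{equation}
Let $K^{\rm top}$ be the part of $K$ that comes from sites with
$\xi(s,x)>h-1/q$. Using \eqref{eq:star} again,
\begin{equation}\label{eq:err2}
\frac{\EE K^{\rm top}}{K_0}
\le\frac{|I|}{K_0}\int_{h-1/q}^h2e^{-2qr}e^{q(r+\beta)}\,dr
\le\frac Cq\,e^{y-qh}\le Cq .
\end{equation}

\textit{Step 3: raising one weight.} Let $B\subset\RR$ be a Borel set and
$0\le\ell\le1/q$. For $s\in I$ and $x\in\ZZ^d$, let
\[
\Omega_{s,x}=\{\Phi\in B,\ K\ge K_0,\ w_{s,x}>0,\ \xi(s,x)\le h-1/q\}.
\]
The ratios $w_{s,x}/K$ add up to one when $K>0$. By \eqref{eq:err1} and
\eqref{eq:err2},
\begin{equation}\label{eq:split}
\PP(\Phi\in B)\le2\eta+Cq+\sum_{s\in I}\sum_x
\EE\Big[\frac{w_{s,x}}K\one_{\Omega_{s,x}}\Big].
\end{equation}
Fix $(s,x)$. A prime denotes a quantity evaluated after adding $\ell$ to
$\xi(s,x)$, with all other variables unchanged. On $\Omega_{s,x}$ the maximizer
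stays the same, $\Phi'\in B+\ell$, and $|\xi'(s,x)|\le h$. Every marginal
probability $m_i(\cdot)$ changes by a factor in $[e^{-\ell},e^\ell]$, so every
$g_i$ changes by a factor in $[e^{-1},e]$. Consequently, on $\Omega_{s,x}$,
\[
w_{s,x}\,\varphi(\xi(s,x))=g_se^{-2q\xi(s,x)}
\le e^3\,w'_{s,x}\,\varphi(\xi'(s,x)),
\qquad K'\le eK+\sup\theta\le4K .
\]
Integrate in $\xi(s,x)$ with respect to Lebesgue measure, which is translation
invariant, and then in the other variables. With the convention $0/0=0$, this
gives
\[
\EE\Big[\frac{w_{s,x}}K\one_{\Omega_{s,x}}\Big]
\le4e^3\,\EE\Big[\frac{w_{s,x}}K\one_{\{\Phi\in B+\ell\}}\Big].
\]
Substituting in \eqref{eq:split}, we arrive at
\[
\PP(\Phi\in B)\le2\eta+Cq+4e^3\,\PP(\Phi\in B+\ell).
\]
Now let $B$ be a half-open interval of length $L$. The multiples $\ell$ of $L$
in $[0,1/q]$ give at least $1/(qL)$ disjoint translates of $B$. One of them has
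$\PP(\Phi\in B+\ell)\le qL$, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:var}}\label{sec:var}

Here $\nu=\delta_0$, $\Phi=F$ and $I=\{1,\dots,t\}$.

\begin{proof}[Proof of \eqref{eq:var}]
For large $t$, choose
\[
q=(\log\log t)^{-1/(2\alpha)},\qquad y=(\log t)^{1/4}.
\]
Then $T(q)=\exp(C_2\sqrt{\log\log t})=(\log t)^{o(1)}$ and
$h=(\log t)^{1/4+o(1)}$. So $y\ge T(q)^2$ and $t\ge\exp(C_3h^2)$ for large $t$.

Suppose that $\sigma_t\le1/q$. Proposition \ref{prop:frac}(ii) gives
$\eta_t\le Cq^{-1}T(q)y^{-b}\le q$ for large $t$. By Proposition
\ref{prop:anti}, every interval of length $L=c/q$ contains $F$ with probability
at most $1/2$, for a suitable $c>0$. Hence $\Var F\ge L^2/8$. By
\eqref{eq:gumbel}, $\Var F=\sigma_t^2+\pi^2/6$.

Whether or not $\sigma_t\le1/q$, we conclude that
$\sigma_t^2\ge cq^{-2}=c(\log\log t)^{1/\alpha}$ for all large $t$. This proves
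\eqref{eq:var} with $\kappa=1/(2\alpha)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:levy}]
Fix $q\in(0,\frac12]$ and $y\ge T(q)^2$. Since $\PP(|\mathsf G|\le2)\ge1/2$,
\eqref{eq:gumbel} and Proposition \ref{prop:anti} give, for all large $t$ and
all $x$,
\[
\PP(|\log Z_t-x|\le L)\le2\,\PP(|F-x|\le L+2)\le C\big(q(L+3)+\eta_t\big).
\]
By Proposition \ref{prop:frac}(i), the upper limit of the averages in
\eqref{eq:levy} is at most $C(q(L+3)+T(q)y^{-b})$. Let $y\to\infty$ and then
$q\to0$.
\end{proof}

\section{The favorite region -- Proof of Theorem \ref{thm:region}}
\label{sec:region}

Fix $q\in(0,\frac12]$. Choose $y\ge T(q)^2$ with $T(q)y^{-b}\le q$, and let $h$
be as in Proposition \ref{prop:anti}. Put $R_0=\lceil\exp(C_3h^2)\rceil$ and
$R=2R_0$. Define
\[
D^\nu_{t,s}=(\mu^\nu_t)^{\otimes2}\big(|S_s-S'_s|>R\big).
\]
For $R_0\le s\le t$, let $\Gamma$ be the gap of Section \ref{sub:gumbel} for
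the set
\[
\mathcal A=\{\pi:|\pi_s-\pi^*_s|>R\}.
\]
Let $I=\{s-R_0+1,\dots,s\}$. A path that meets $\pi^*$ at a time in $I$ is
within distance $2R_0$ of it at time $s$, so it does not belong to
$\mathcal A$. Therefore $\Gamma$ is additive on $I$. By \eqref{eq:gap} and
Proposition \ref{prop:anti},
\begin{equation}\label{eq:D}
\EE D^\nu_{t,s}=\EE\mu^\nu_t(\mathcal A)\le2\,\PP(0\le\Gamma<1)
\le C(q+\eta_t^\nu),\qquad R_0\le s\le t .
\end{equation}

\begin{proof}[Proof of \eqref{eq:corridor}]
For $\nu=\delta_0$ and $s<R_0$ we have $D_{t,s}=0$. Hence \eqref{eq:D} and
Proposition \ref{prop:frac}(i) give
$\frac1n\sum_{t\le n}\max_{s\le t}\EE D_{t,s}\le Cq$ for every $n$. The left
side is nonincreasing in $R$, and $q$ is arbitrary.
\end{proof}

\begin{proof}[Proof of \eqref{eq:region}]
By \eqref{eq:D} and Proposition \ref{prop:frac}(i), for every $n$ and every
$\nu$ supported in $[-n^2,n^2]^d$,
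\begin{equation}\label{eq:block}
\sum_{t=1}^n\EE D^\nu_{t,t}\le Cqn+R_0 .
\end{equation}
For $k\ge1$, let $Q_k=\sum_{k^2<t\le(k+1)^2}D_{t,t}$, so that
$0\le Q_k\le2k+1$. Let $\nu_k$ be the law of the endpoint under $\mu_{k^2}$. It
is $\cf_{k^2}$-measurable and supported in $[-k^2,k^2]^d$. The law of the
endpoint under $\mu_{k^2+t}$ is that of the polymer of length $t$ started from
$\nu_k$, in the environment after time $k^2$. So \eqref{eq:block} with $n=2k+1$
gives
\[
\EE[Q_k\mid\cf_{k^2}]\le Cq(2k+1)+R_0 .
\]
The martingale $\sum_kk^{-2}(Q_k-\EE[Q_k\mid\cf_{k^2}])$ is bounded in $L^2$,
so it converges almost surely. Kronecker's lemma then shows that, almost
surely,
\[
\limsup_{n\to\infty}\frac1n\sum_{t=1}^nD_{t,t}\le Cq .
\]
Choose $q$ with $Cq\le\delta^2$. The times with $D_{t,t}>\delta$ then have
upper density at most $\delta$. At every other time,
$\max_x\mu_t(|S_t-x|\le R)\ge1-D_{t,t}\ge1-\delta$.
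\end{proof}

\section{Appendix}\label{sec:app}

The two lemmas below were used in Sections \ref{sec:lyap} and \ref{sec:frac}.
Their proofs rely only on Section \ref{sec:prelim}. The first one turns a
positive exponent into bridges of a prescribed height.

\begin{lemma}\label{lem:passage}
There is $T_0=T_0(d,\beta)$ with the following property. Let $0<p\le1$,
$T\ge T_0$ and $U\ge T^A$, and assume that $\psi(p)\ge1/T$. Then there are
$1\le\tau\le3T\log U$ and $z\in\ZZ^d$ such that
\[
\PP\big(Y_\tau(z)^p\ge U\big)\ge U^{-1-\ep}.
\]
\end{lemma}

\begin{proof}
We omit the order $p$ from $\Theta$, $G$ and $\psi$. Set
\[
U_1=U^{1+\ep/4},\qquad n=\lceil T\log(2U_1)\rceil,\qquad
r=1+4/\ep,\qquad C_*=2d\,e^{r\beta^2/2}.
\]
We have $T^{d+1}\le U^{\ep/16}$. So, if $T_0$ is large,
\begin{equation}\label{eq:absorb}
n\le3T\log U,\qquad 2nV_nC_*\le U^{\ep/8}.
\end{equation}
Let $\zeta\ge1$ be the first time $s$ with $\Theta_s\ge U_1$. By
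\eqref{eq:psi}, $G_{n-s}\le V_ne^{n\psi}$ for $s\le n$. Applying
\eqref{eq:cond} on each event $\{\zeta=s\}$, we get
\[
e^{n\psi}\le G_n\le U_1+V_ne^{n\psi}\,\EE[\Theta_\zeta\one_{\{\zeta\le n\}}].
\]
Since $U_1\le e^{n\psi}/2$, some $\tau\in\{1,\dots,n\}$ satisfies
\begin{equation}\label{eq:first}
\EE[\Theta_\tau\one_{\{\zeta=\tau\}}]\ge\frac1{2nV_n}.
\end{equation}

Next we control the overshoot. As $\lambda\ge0$,
\[
\Theta_\tau\le\sum_xY_{\tau-1}(x)^p\sum_{|y-x|=1}e^{p\xi(\tau,y)} .
\]
The event $\{\zeta\ge\tau\}$ belongs to $\cf_{\tau-1}$, and
$\Theta_{\tau-1}<U_1$ on it. Minkowski's inequality, applied conditionally on
$\cf_{\tau-1}$, gives $\|\Theta_\tau\one_{\{\zeta\ge\tau\}}\|_r\le C_*U_1$.
Since $r/(r-1)=1+\ep/4$, H\"older's inequality with \eqref{eq:first} and
\eqref{eq:absorb} yields
\[
\PP(\Theta_\tau\ge U_1)\ge\PP(\zeta=\tau)\ge(2nV_nC_*U_1)^{-(1+\ep/4)}
\ge U^{-(1+3\ep/8)(1+\ep/4)} .
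\]
The sum $\Theta_\tau$ has at most $V_n\le U^{\ep/8}$ nonzero terms. On the
event $\{\Theta_\tau\ge U_1\}$, one of them is at least $U_1/V_n\ge U$. The
lemma follows because $(1+3\ep/8)(1+\ep/4)+\ep/8\le1+\ep$.
\end{proof}

The second lemma bounds the increments of $a_t$ at every time, in terms of the
variance at that time.

\begin{lemma}\label{lem:delete}
For integers $1\le\tau\le t$,
\[
a_{t+\tau}-a_t-\lambda\tau\le C(1+\sigma_t)\,\tau^{1-b}.
\]
\end{lemma}

\begin{proof}
Let $k=\lceil\tau^{1-1/(2d)}\rceil\le\tau$ and $\ell=\tau+k$. We shall remove
$\ell$ layers from an environment of length $t+\tau$ and put $k$ fresh layers
in their place.

Let $\mathcal V$ be a maximal subset of
$\{v\in\ZZ^d:|v|\le\ell+1,\ |v|\equiv\tau\bmod2\}$ with mutual distances at
least $k$. Comparing volumes gives
$|\mathcal V|\le(8\tau/k)^d\le8^d\tau^{1/2}$. Let $z$ be a possible
displacement of the walk in $\ell$ steps. Some point within distance $1$ of $z$
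has the parity of $\tau$, so there is $v(z)\in\mathcal V$ with
$|z-v(z)|\le k$. Moreover $|z-v(z)|\equiv k\bmod2$. Thus $z-v(z)$ is a possible
displacement in $k$ steps.

Let $J=\lfloor(t+\tau)/\ell\rfloor\ge1$, and fix $1\le j\le J$. Write
\[
Z^-(x)=Z_{0,(j-1)\ell}(0,x),\qquad Z^{(j)}=Z_{(j-1)\ell,\,j\ell},\qquad
Z^+(x)=Z_{j\ell,\,t+\tau}(x,\cdot).
\]
Let $Z'$ be the kernel of $k$ independent fresh layers. For $v\in\mathcal V$,
the variable
\[
\widehat Z_v=\sum_{x,x'}Z^-(x)\,Z'(x,x')\,Z^+(x'+v)
\]
has the law of $Z_t$. Bounding a maximum by an $\ell^2$ norm, we get
\begin{equation}\label{eq:max}
\EE\max_{v\in\mathcal V}\log\widehat Z_v\le a_t+\sigma_t|\mathcal V|^{1/2}
\le a_t+C\sigma_t\tau^{1/4}.
\end{equation}

Under $\mu_{t+\tau}$, the pair $(S_{(j-1)\ell},\,S_{j\ell}-S_{(j-1)\ell})$ has
the law
\[
m(x,z)=Z^-(x)\,Z^{(j)}(x,x+z)\,Z^+(x+z)/Z_{t+\tau}.
\]
Put $m(z)=\sum_xm(x,z)$. In $\widehat Z_{v(z)}$, keep only the terms with
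$x'=x+z-v(z)$. This gives
\[
\widehat Z_{v(z)}\ge Z_{t+\tau}\,m(z)\sum_x\frac{m(x,z)}{m(z)}\,
\frac{Z'(x,x+z-v(z))}{Z^{(j)}(x,x+z)} ,
\]
where the sum runs over $m(x,z)>0$. Take logarithms, apply Jensen's inequality
in $x$, and average over $z$ with the weights $m(z)$. The entropy of these
weights is at most $\log V_\ell$. The kernel $Z'$ is independent of $m$, and
keeping a single path shows that $\EE\log Z'(x,x+z-v(z))\ge-k\log(2d)$.
Therefore
\begin{equation}\label{eq:window}
\EE\max_{v\in\mathcal V}\log\widehat Z_v
\ge a_{t+\tau}-\log V_\ell-k\log(2d)
-\EE\int\log Z^{(j)}(S_{(j-1)\ell},S_{j\ell})\,d\mu_{t+\tau}.
\end{equation}

For every path $S$ started at $0$, the product of the
$Z^{(j)}(S_{(j-1)\ell},S_{j\ell})$ over $1\le j\le J$ is at most $Z_{J\ell}$.
So the last expectation in \eqref{eq:window}, averaged over $j$, is at most
$a_{J\ell}/J\le\lambda\ell$. Combining this with \eqref{eq:max}, we find
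\[
a_{t+\tau}-a_t-\lambda\tau
\le C\sigma_t\tau^{1/4}+(\lambda+\log(2d))\,k+\log V_\ell
\le C(1+\sigma_t)\,\tau^{1-b}. \qedhere
\]
\end{proof}

\end{document}
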